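\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=3cm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{introtheorem}{Theorem}
\newtheorem{introcor}[introtheorem]{Corollary}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{obs}[thm]{Observation}
\newtheorem{claim}[thm]{Claim}
\newtheorem{qn}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\val}{val}

\title[Commensurability of RACGs to RAAGs]{It is undecidable whether a right-angled Coxeter group is commensurable to a right-angled Artin group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

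\begin{abstract}
We prove that no algorithm decides, from the defining graph, whether a right-angled Coxeter group (RACG) is commensurable to some right-angled Artin group (RAAG). The problem remains undecidable for RACGs of bounded dimension that are all quasi-isometric to one fixed RAAG. This rules out a checkable graph-theoretic answer to a question of Dani and Levcovitz. We also show that there is a RACG which is both quasi-isometric and measure equivalent to a RAAG, but is commensurable to no RAAG.
\end{abstract}
\maketitle

\section{Introduction}

A finite simplicial graph $\Gamma$ determines two groups. The \emph{right-angled Artin group} (RAAG) $A_\Gamma$ is generated by the vertices of $\Gamma$, subject to the relations that adjacent vertices commute. The \emph{right-angled Coxeter group} (RACG) $W_\Gamma$ is its quotient by the squares of the generators. Two groups are \emph{commensurable} if they have isomorphic finite-index subgroups.

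Davis and Januszkiewicz found a RACG in the commensurability class of each RAAG \cite{DJ}. This article concerns the converse problem, posed by Dani--Levcovitz \cite[Question 1.2]{DL} and again by Genevois \cite[Question 1.1]{Gen}.

\begin{qn}\label{qn}
For which graphs $\Gamma$ is $W_\Gamma$ commensurable to a RAAG?
\end{qn}

Work on this question has sought conditions that can be checked on $\Gamma$. For triangle-free $\Gamma$, Dani--Levcovitz characterize the finite-index visual RAAG subgroups of $W_\Gamma$, and they answer Question~\ref{qn} when $\Gamma$ is also planar and $W_\Gamma$ is one-ended \cite{DL}. Cashen--Edletzberger give an algorithm that finds such a subgroup or reports that none exists \cite{CE}. Cashen shows that one exists whenever $\Gamma$ is triangle-free and $W_\Gamma$ lies in the quasi-isometry class of the tree RAAGs \cite{Cas}. Cashen--Dani--Edletzberger--Karrer develop enough constructions and obstructions to settle the quasi-isometry version of the question for triangle-free graphs with at most ten vertices \cite{CDEK}.

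Our main theorem shows that no such criterion exists in general, even if the quasi-isometry type of the group is known.

\begin{introtheorem}\label{thmA}
There is no algorithm which, given a finite simplicial graph $\Gamma$, decides whether $W_\Gamma$ is commensurable to a RAAG.

Moreover, there are a RAAG $A_0$ and an integer $d$ such that no algorithm decides this for all graphs $\Gamma$ of clique number at most $d$ with $W_\Gamma$ quasi-isometric to $A_0$.
\end{introtheorem}

Commensurability can always be confirmed by a search. It follows that every effective list of obstructions is incomplete.

\begin{introcor}\label{corB}
The set of graphs $\Gamma$ such that $W_\Gamma$ is commensurable to no RAAG is not recursively enumerable. If ZFC is consistent, then some graph belongs to this set although ZFC does not prove that it does.
\end{introcor}

The same construction shows that the invariants of quasi-isometry and of measure equivalence, taken together, do not suffice to answer Question~\ref{qn}.

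\begin{introtheorem}\label{thmC}
There are a RACG $W$ and a RAAG $A$ which are quasi-isometric and measure equivalent, and such that $W$ is not commensurable to any RAAG.
\end{introtheorem}

Our value of $d$ is large, and we make no claim about triangle-free graphs. We also do not address the problem of deciding whether $W_\Gamma$ \emph{contains} a finite-index RAAG.

The proof of Theorem~\ref{thmA} has three parts. The first, in Section~\ref{sec:racg}, deals with the fact that the RAAG in Question~\ref{qn} is not specified. From two RAAGs $G$ and $H$ we build a RACG, in such a way that any RAAG commensurable to it contains an element which carries a branch containing $G$ to a branch containing $H$. We work with a version of the extension graph of Kim--Koberda \cite{KK}, and we recover group elements from cycles in this graph, following an idea of Bestvina--Kleiner--Sageev \cite{BKS} and Huang \cite{Hua}. The construction multiplies two vertex groups of a graph product by $\Z/2$. Escalier--Horbez have observed that this operation can change the commensurability class of a graph product without changing its quasi-isometry class \cite{EH}.

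In Section~\ref{sec:raags} we associate RAAGs $G_w$ and $H_w$ to a rational probability distribution $w$. Roughly, they are commensurable when $w$ records the local statistics of a labelled finite set acted on by a certain product of two virtually free groups. The idea of extracting numerical constraints from the action of a commensuration on centralizers is due to Casals-Ruiz--Kazachkov--Zakharov \cite{CKZ}. Our commensurations are built by extending a product construction of Januszkiewicz--\'Swi\k{a}tkowski \cite{JS}.

In Section~\ref{sec:games} we show that these statistics cannot be computed. The source of undecidability is the theorem $\mathrm{MIP}^*=\mathrm{RE}$ of Ji--Natarajan--Vidick--Wright--Yuen \cite{MIP}. The passage from games to group representations is standard \cite{Fri}, as is the passage from representations to finite actions by means of Gaussian processes and a theorem of Lubotzky--Shalom \cite{LS}; see \cite{BK}.

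\section{Background}

\subsection{Basic terminology and notation}

We write $[n]=\{1,\dots,n\}$, and $F_n$ for the free group of rank $n$. Two groups are \emph{strongly commensurable} if they have isomorphic subgroups of the same finite index.

A graph product $G$ over a finite graph is \emph{admissible} if each vertex group is $\Z$ or $\Z/2$, and at most two are $\Z/2$. In particular, RAAGs are admissible. We identify vertices with generators. A set $S$ of vertices generates a \emph{special} subgroup $G_S$, and $\lk(S)$ is the set of vertices adjacent to every vertex of $S$. Two vertices are \emph{twins} if they have the same star. Centralizers in $G$ are denoted by $C(\cdot)$.

Applying the retraction $G\to G_S$ gives the first three facts below. The fourth is the usual doubling construction.
\begin{enumerate}
\item[(F1)] The normalizer of $G_S$ is $G_S\,C(G_S)$.
\item[(F2)] The group $G_S\cap gG_{S'}g^{-1}$ is conjugate into $G_{S\cap S'}$.
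\item[(F3)] A vertex which is conjugate into $G_S$ lies in $S$.
\item[(F4)] Consider the map $G\to\Z/2$ which sends one vertex $v$ to $1$ and the others to $0$. If $v$ has infinite order, the kernel is the graph product on two copies of the graph glued along $\st(v)$. If $v$ has order two, the same holds after deleting $v$.
\end{enumerate}

\subsection{Centralizers and atoms}

The next theorem is due to Servatius for RAAGs and to Barkauskas for graph products.

\begin{thm}[\cite{Ser,Bar}]\label{thm:cent}
Let $G$ be admissible. Every element of $G$ is conjugate to a cyclically reduced one. Suppose $g$ is cyclically reduced with support $S$. Write $S$ as the join of subgraphs $S_1,\dots,S_k$ which are not joins, and write $g=g_1\cdots g_k$ with $g_i\in G_{S_i}$. Then
\[C(g)=C_1\times\dots\times C_k\times G_{\lk(S)},\]
where $g_i\in C_i\le G_{S_i}$. The group $C_i$ equals $G_{S_i}$ if $|S_i|=1$, and is infinite cyclic otherwise.
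\end{thm}

We call the $g_i$ the \emph{factors} of $g$. Let $G^\circ$ be the kernel of the natural map from $G$ to the direct product of its finite vertex groups. If $g\in G^\circ$ is cyclically reduced, then its factors lie in $G^\circ$ and have infinite order, and $g^m$ has factors $g_i^m$. Hence $G^\circ$ is torsion-free, and
\begin{equation}\label{eq:roots}
C(g^m)=C(g)\qquad\text{for all $g\in G^\circ$ and $m\ne0$.}
\end{equation}

Put $Z(\cdot)=C(\cdot)\cap G^\circ$. A subgroup is \emph{closed} if it has the form $Z(Y)$ with $Y\subset G^\circ$. By \eqref{eq:roots}, an element of $G^\circ$ with a nonzero power in a closed subgroup belongs to that subgroup.

A \emph{commensuration} between admissible groups $G$ and $H$ is an isomorphism $\phi:K\to K'$ between finite-index subgroups of $G^\circ$ and $H^\circ$.

\begin{lemma}\label{lem:star}
A commensuration induces a bijection $P\mapsto P^*$ from the closed subgroups of $G$ to those of $H$, determined by $\phi(P\cap K)=P^*\cap K'$. It is $\phi$-equivariant, and it respects inclusions, intersections and the operation $Z$.
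\end{lemma}

\begin{proof}
Every element of $G^\circ$ has a nonzero power in $K$. By \eqref{eq:roots}, replacing the elements of a set by such powers does not change its centralizer. So $P\mapsto P\cap K$ maps the closed subgroups onto the centralizers in $K$ of subsets of $K$, and it respects the listed operations. It is injective, since $P$ consists of the elements of $G^\circ$ with a nonzero power in $P\cap K$. The same applies to $K'$ in $H$.
\end{proof}

\begin{definition}[Atoms]
An \emph{atom} is a minimal non-trivial closed subgroup which is not cyclic.
\end{definition}

If $P$ is an atom and $1\neq g\in P$, then $P=Z(Z(g))$. So $P$ is abelian, and its non-trivial elements all have the same centralizer in $G^\circ$. A commensuration induces a bijection on atoms which preserves rank and commutation.

\begin{lemma}\label{lem:atoms}
Let $G$ be admissible.
\begin{enumerate}
\item Every atom is conjugate to $Z(Z(v))$ for some vertex $v$ of infinite order.
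\item If $G$ is a RAAG, every atom is conjugate to the subgroup generated by a class of twins.
\item Let $P$ be generated by a set $S$ of at least two twins of infinite order. If $G^\circ\cap G_{\lk(S)}$ has trivial center, then $P$ is an atom.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) After conjugating, an atom $P$ contains a cyclically reduced element $g\ne1$. The factors of $g$ are central in $Z(g)$, so they lie in $P$. We may therefore assume that $g$ has only one factor, with support $S$. If $|S|=1$ we are done.

Otherwise $C(g)\cong\Z\times G_{\lk(S)}$. As $P$ is not cyclic, it contains a non-trivial $h\in G_{\lk(S)}$. Conjugation by $G_{\lk(S)}$ preserves $P$, so we may again assume that $h$ is cyclically reduced and has one factor, with support $S'\subset\lk(S)$. If $|S'|=1$ we are done.

In the remaining case, $G^\circ\cap G_S$ centralizes $h$, hence $g$, and so it is cyclic. Since $S$ is not a join, all of its vertices must be involutions. The same holds for $S'$. This gives four vertices of order two, a contradiction.

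(2) The group $Z(Z(v))$ is generated by the vertices $u$ with $\st(v)\subset\st(u)$. If it is an atom, all of these stars are equal.

(3) We have $Z(P)=P\times(G^\circ\cap G_{\lk(S)})$, whose center is $P$. Moreover $Z(g)=Z(P)$ for every non-trivial $g\in P$. So $P$ is closed and minimal.
\end{proof}

\begin{lemma}\label{lem:link}
Consider a commensuration between RAAGs. Let $P$ be an atom with $Z(P)=P\times L$, where $L$ is closed. Suppose $P^*$ is special, and write $Z(P^*)=P^*\times L'$ with $L'$ special. Then $L^*=L'$.
\end{lemma}

\begin{proof}
We have $Z(L)\not\subset Z(P)$, since otherwise $P\subset Z(Z(L))=L$. Hence $Z(L^*)\not\subset Z(P^*)$. By Theorem~\ref{thm:cent}, an element of $P^*\times L'$ with non-trivial first coordinate has its centralizer inside $Z(P^*)$. Therefore $L^*\subset L'$. Now $P^*L^*$ has finite index in $Z(P^*)$, so $L^*$ has finite index in $L'$. Being closed, it equals $L'$.
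\end{proof}

A \emph{pentagon} is a sequence of atoms $(P_1,\dots,P_5)$, indexed modulo $5$, in which consecutive terms commute.

\begin{lemma}\label{lem:pentagon}
Let $(P_1,\dots,P_5)$ be a pentagon in an admissible group $G$. Suppose that each $P_i$ is conjugate to a subgroup generated by twins, and that each $C(P_{i-1})\cap C(P_{i+1})$ is abelian. Then a single element of $G$ conjugates all of the $P_i$ to special subgroups.
\end{lemma}

\begin{proof}
As for RAAGs and RACGs, the Cayley graph of $G$ is the $1$-skeleton of a CAT(0) cube complex in which cosets of special subgroups are convex. To the hyperplane $\mathfrak h$ dual to an edge from $h$ to $hu$, associate the element $t(\mathfrak h)=huh^{-1}$. Crossing hyperplanes have commuting elements.

The hyperplane $\mathfrak h$ crosses $gG_S$ if and only if $t(\mathfrak h)\in gG_Sg^{-1}$. One direction is clear. For the other, take $g=1$, and let $h'$ be the retraction of $h$ to $G_S$. Then $u\in S$ and $h\in h'u^kG_{\lk(u)}$ for some $k$, so $\mathfrak h$ is dual to an edge of $G_S$.

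Write $P_i=g_iP_i^0g_i^{-1}$ with $P_i^0$ generated by twins, and let $Y_i=g_iC(P_i^0)$. Then $\mathfrak h$ crosses $Y_i$ exactly when $t(\mathfrak h)\in C(P_i)$. We show that the $Y_i$ intersect pairwise.

Suppose $\mathfrak h$ separates $Y_1$ from $Y_2$. Choose a hyperplane $\mathfrak k$ with $t(\mathfrak k)\in P_1$. It crosses $Y_1$ and $Y_2$, so it crosses $\mathfrak h$. Then $t(\mathfrak h)\in C(t(\mathfrak k))=C(P_1)$, so $\mathfrak h$ crosses $Y_1$, which is absurd. Thus consecutive $Y_i$ intersect.

Suppose $\mathfrak h$ separates $Y_1$ from $Y_3$. Then it crosses $Y_2$, and also one of $Y_4$ and $Y_5$. By symmetry we may assume it crosses $Y_4$. The abelian group $C(P_2)\cap C(P_4)$ then contains $t(\mathfrak h)$ and $P_3$, so $\mathfrak h$ crosses $Y_3$, which is again absurd.

By the Helly property, the $Y_i$ have a common vertex $g$, and $g^{-1}P_ig=P_i^0$ for all $i$.
\end{proof}

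\subsection{Matchings}

We will construct isomorphisms between finite-index subgroups without choosing base points. If $G$ acts on a set $\Xi$, the \emph{action groupoid} $G\ltimes\Xi$ has object set $\Xi$, and an arrow $(g,x)$ from $x$ to $gx$ for all $g$ and $x$.

\begin{definition}[Matchings]
A \emph{matching} between $G$ and $H$ consists of actions of both groups on a non-empty finite set $\Xi$, and an isomorphism $\theta:G\ltimes\Xi\to H\ltimes\Xi$ which is the identity on objects. A \emph{measured matching} is defined in the same way, except that $\Xi$ is a standard probability space, the actions preserve the measure, and $\theta$ is Borel.
\end{definition}

We also write $\theta(g,x)$ for the element of $H$ which labels the image of $(g,x)$.

For two transitive actions on the same set, any isomorphism between the stabilizers of a point extends to a matching. Hence a matching exists if and only if $G$ and $H$ are strongly commensurable. A measured matching makes $G$ and $H$ measure equivalent. Indeed, the action
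\begin{equation}\label{eq:coupling}
g\cdot(x,h)=(gx,\theta(g,x)h)
\end{equation}
on $\Xi\times H$ commutes with right multiplication by $H$, and $\Xi\times\{1\}$ is a fundamental domain for both actions.

\begin{obs}\label{obs:glue}
Let $G$ be the quotient of a free product of groups $G_i$ by relations saying that certain subgroups of different factors commute. Let $H$ be obtained from groups $H_i$ by the same pattern of relations. Suppose we have matchings between $G_i$ and $H_i$ on a common set $\Xi$, which restrict to matchings between corresponding subgroups in these relations. Suppose that whenever $g$ and $g'$ are required to commute, their actions commute and $\theta(g,g'x)=\theta(g,x)$. Suppose the same holds for $H$ and $\theta^{-1}$.

Then the matchings extend to a matching between $G$ and $H$. This is because \eqref{eq:coupling} respects the relations, so that $\theta$ and $\theta^{-1}$ extend to functors, and these are mutually inverse on generators. The measured case is the same.
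\end{obs}

The following is known; see \cite{JS} and \cite{HH}.

\begin{lemma}\label{lem:products}
Consider two graph products of finitely generated groups over the same finite graph. If corresponding vertex groups admit matchings, then so do the graph products. The same is true for measured matchings and for bilipschitz equivalences.
\end{lemma}

\begin{proof}
For matchings, take the product of the underlying sets, let each vertex group act on its own coordinate, and apply Observation~\ref{obs:glue}. For bilipschitz bijections, normalize them to fix the identity and apply them to each syllable of a reduced word. Right multiplication by a generator alters, adds or removes a single final syllable, so the resulting bijection is bilipschitz.
\end{proof}

\section{From a pair of RAAGs to a RACG}\label{sec:racg}

Let $G$ and $H$ be RAAGs with trivial center. We define a graph product $\Pi(G,H)$ with the following vertex groups and adjacencies.
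\begin{enumerate}
\item Free abelian groups $V_1,\dots,V_5$ form a $5$-cycle.
\item For $i\in\{1,3\}$ there is a \emph{wing} at $V_i$. It consists of free abelian groups $S_i$ and $S_i'$, and of two \emph{branches}, one for $X=G$ and one for $X=H$. The branch for $X$ consists of free abelian groups $Q_i^X$ and $R_i^X$ and a copy of $X$. The groups $V_i,S_i,Q_i^X,R_i^X,S_i'$ form a $5$-cycle, and the copy of $X$ is adjacent to $Q_i^X$ and $R_i^X$.
\item For $i\in\{1,3\}$, a group $\langle\epsilon_i\rangle$ of order two is adjacent to $V_{i-1}$, $V_i$, $V_{i+1}$ and the whole wing at $V_i$.
\end{enumerate}
We call the free abelian groups named here \emph{blocks}. We give $Q_i^G$ and $Q_i^H$ the same rank, and likewise $R_i^G$ and $R_i^H$. Otherwise the ranks are distinct, say $2,\dots,14$. The two branches of a wing are distinct even when $G=H$.

Splitting each vertex group into its standard generators exhibits $\Pi(G,H)$ as an admissible group. Let $W(G,H)$ be the RACG obtained by replacing every infinite cyclic vertex group with $\Z/2\ast\Z/2$. Let $A(G)$ be the RAAG obtained from $\Pi(G,H)$ by deleting $\epsilon_1$, $\epsilon_3$ and the two branches for $H$.

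\begin{prop}\label{prop:yes}
The group $W(G,H)$ is commensurable to $\Pi(G,H)$, and $\Pi(G,G)$ is commensurable to $A(G)$. In particular, if $G$ and $H$ are strongly commensurable, then $W(G,H)$ is commensurable to a RAAG.
\end{prop}

\begin{proof}
The first statement follows from Lemma~\ref{lem:products}, as $\Z$ and $\Z/2\ast\Z/2$ are strongly commensurable.

Let $\Pi'$ be obtained from $\Pi(G,G)$ by deleting $\epsilon_1$ and one branch at $V_1$. Apply (F4) to $\epsilon_1$ in $\Pi(G,G)$, and to a generator of $V_1$ in $\Pi'$. In both cases, the resulting graph has one wing with two branches at $V_1$, has no vertex $\epsilon_1$, and has two copies of everything else, glued along $V_5\cup V_1\cup V_2$. So $\Pi(G,G)$ and $\Pi'$ are commensurable. The same argument at $V_3$ shows that $\Pi'$ and $A(G)$ are commensurable.

The last statement now follows from Lemma~\ref{lem:products}.
\end{proof}

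The converse below places no restriction on the RAAG.

\begin{thm}\label{thm:no}
If $W(G,H)$ is commensurable to some RAAG, then $G$ and $H$ are commensurable.
\end{thm}

\begin{proof}
Put $\Pi=\Pi(G,H)$, and fix a commensuration $\phi:K\to K'$ from $\Pi$ to a RAAG $A$. Assume, for a contradiction, that $G$ and $H$ are not commensurable.

We first find the atoms of $\Pi$. The link of any block generates a free product of two infinite groups, or the direct product of such a group with some $\langle\epsilon_i\rangle$. So each block is an atom, by Lemma~\ref{lem:atoms}(3). If $v$ is a generator of the copy of $X$ in a branch, then $Z(Z(v))$ properly contains $Q_i^X$ and is not an atom. By Lemma~\ref{lem:atoms}(1), the atoms are exactly the conjugates of the blocks.

Call a pentagon of $\Pi$ \emph{main} if its ranks are those of $(V_1,\dots,V_5)$, and a \emph{wing pentagon} if its ranks are those of some $(V_i,S_i,Q_i^X,R_i^X,S_i')$. The stars of two non-consecutive blocks in any of these cycles intersect in a clique. By (F2), main pentagons and wing pentagons satisfy the hypotheses of Lemma~\ref{lem:pentagon}. Their images in $A$ do as well, by Lemma~\ref{lem:star}, Lemma~\ref{lem:atoms}(2) and \eqref{eq:roots}.

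It follows that every main pentagon is conjugate to $x_0=(V_1,\dots,V_5)$. By (F1) the stabilizer of $x_0$ is trivial, so we may identify the set of main pentagons with $\Pi$. For $i\in\{1,3\}$, the \emph{$i$-panel} of a main pentagon consists of the main pentagons which agree with it in positions $i-1$, $i$ and $i+1$. The $i$-panels are the left cosets of
\[C(V_{i-1})\cap C(V_{i+1})=V_i\times\langle\epsilon_i\rangle.\]

The bijection $P\mapsto P^*$ lets us transfer the conjugation action of $A$ to the atoms of $\Pi$. This action preserves ranks and commutation, and it extends the action of $K\cong K'$.

\begin{claim}\label{claim:orbits}
Let $i\in\{1,3\}$, let $x$ be a main pentagon, and let $V$ be its $i$th atom. Then $V^*$ does not act transitively on the $i$-panel of $x$.
\end{claim}

\begin{proof}
After composing $\phi$ with a conjugation, we may assume $x=x_0$. Let $\mathcal P$ be the $i$-panel of $x$, and let $\mathcal Q$ be the set of wing pentagons containing $V_i$, $S_i$ and $S_i'$. The group $V$ acts freely on $\mathcal P$ with two orbits.

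It also acts freely on $\mathcal Q$ with two orbits, represented by the two branches. This follows from Lemma~\ref{lem:pentagon} and (F1), because $C(S_i)\cap C(S_i')=V\times\langle\epsilon_i\rangle$ and $\epsilon_i$ centralizes the wing.

The group $V^*$ preserves $\mathcal P$ and $\mathcal Q$. It is torsion-free, and its finite-index subgroup $\phi(K\cap V)$ acts freely on both sets. So $V^*$ acts freely on both, and on each the number of orbits is
\[\frac{2\,[V:K\cap V]}{[V^*:\phi(K\cap V)]}.\]
Suppose this number is one. Then an element of $A$ carries the pentagon of one branch to that of the other. Since $Z(Q_i^X)\cap Z(R_i^X)=Q_i^X\times R_i^X\times X$, Lemma~\ref{lem:star} shows that $\Z^n\times G$ and $\Z^n\times H$ are commensurable for some $n$. By \eqref{eq:roots}, the center of a finite-index subgroup of either group is its intersection with $\Z^n$. Dividing by centers, we find that $G$ and $H$ are commensurable, contrary to our assumption.
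\end{proof}

Let $\mathcal S$ be the set of main pentagons whose five atoms have special images in $A$. It is finite, and it is non-empty by Lemma~\ref{lem:pentagon} applied in $A$.

Let $x=(P_1,\dots,P_5)\in\mathcal S$ and $i\in\{1,3\}$. By Claim~\ref{claim:orbits}, the $i$-panel of $x$ contains a pentagon $y$ outside the $P_i^*$-orbit of $x$. Choose $h\in A$ with $hy\in\mathcal S$. Conjugate special subgroups are equal by (F3), so $h$ normalizes $P_{i-1}^*$ and $P_{i+1}^*$. Therefore
\[h\in Z(P_{i-1}^*)\cap Z(P_{i+1}^*)=\big(Z(P_{i-1})\cap Z(P_{i+1})\big)^*=P_i^*.\]
Thus $hy$ is an element of $\mathcal S$, distinct from $x$, in the $i$-panel of $x$.

We can therefore walk forever in $\mathcal S\subset\Pi$, multiplying on the right alternately by non-trivial elements of $V_1\times\langle\epsilon_1\rangle$ and of $V_3\times\langle\epsilon_3\rangle$. These two subgroups generate their free product, so the walk never repeats an element. This contradicts the finiteness of $\mathcal S$.
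\end{proof}

\section{RAAGs which record a probability distribution}\label{sec:raags}

We first find pairs of free products whose matchings can realize any positive rational probability distribution. We then describe a \emph{gauge}, which is a group whose attachment forces a prescribed distribution. The groups $G_w$ and $H_w$ are assembled from these two ingredients.

\subsection{Peripheral matchings}

Let $P<B$ and $P_\alpha<B'$ be abelian subgroups, where $\alpha$ ranges over a finite set $\Sigma$. Consider a matching $\theta$ between $B$ and $B'$ on $\Xi$. If $O$ is an orbit of $P$, the stabilizers in $P$ of its points form a single conjugacy class of subgroups of the groupoid $B\ltimes\Xi$. We write $P_O$ for any one of them.

\begin{definition}[Peripheral matchings]
The matching is \emph{peripheral} if it comes with a bijection $O\mapsto(\alpha,O')$, from the $P$-orbits to the pairs consisting of some $\alpha\in\Sigma$ and a $P_\alpha$-orbit, such that $\theta(P_O)$ is conjugate to $(P_\alpha)_{O'}$ in $B'\ltimes\Xi$. We call $\alpha$ the \emph{type} of $O$ and of its points. The \emph{distribution} of the matching is the law of the type of a uniformly random point of $\Xi$.
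\end{definition}

The orbits $O$ and $O'$ need not have the same size. The next lemma exploits this.

\begin{lemma}\label{lem:label}
Let $|\Sigma|=m\ge2$, and let $P$ and the $P_\alpha$ be copies of $\Z^n$. Every positive rational probability vector $p$ on $\Sigma$ is the distribution of a peripheral matching between $P\ast F_{m-1}$ and $\mathop{\ast}_{\alpha\in\Sigma}P_\alpha$.
\end{lemma}

\begin{proof}
Choose $N$ so that every $Np_\alpha$ is an integer. On $[N]$, let $P$ act with $m$ orbits, of sizes $Np_\alpha$, and let $F_{m-1}$ and each $P_\alpha$ act transitively. By the Kurosh theorem, a point stabilizer on either side is the free product of a free group with $m$ copies of $\Z^n$, one for each of the orbits under consideration. Both stabilizers have Euler characteristic $-N(m-1)$, so the two free groups have the same rank. Any isomorphism which pairs up the factors as prescribed extends to the required matching.
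\end{proof}

\subsection{Gauges}

Now suppose $B$ and $B'$ are RAAGs, and that $P$ and the $P_\alpha$ are non-trivial special abelian subgroups. Fix positive integers $\rho_\alpha$, called \emph{weights}, and put $\rho=\sum\rho_\alpha$. Let $U$ and $U_\alpha$ be copies of $\Z^n$ for some $n\ge2$. Define
\begin{align*}
X&=D\times\big((P\times\langle b\rangle)\ast U\big), & D&=F_{\rho+1},\\
X_\alpha&=D_\alpha\times\big((P_\alpha\times\langle b_\alpha\rangle)\ast U_\alpha\big), & D_\alpha&=F_{\rho_\alpha+1},
\end{align*}
where $b$ and $b_\alpha$ have infinite order. Note that $\chi(X)=\rho$ and $\chi(X_\alpha)=\rho_\alpha$.

Let $M=B\ast_PX$, and let $M'$ be obtained by amalgamating $B'$ with each $X_\alpha$ along $P_\alpha$. These groups are RAAGs, and we say they are obtained by \emph{attaching gauges}.

\begin{lemma}\label{lem:gauge-nec}
Suppose the atoms of rank $n$ in $M$ and $M'$ are exactly the conjugates of $U$ and of the $U_\alpha$. Let $\phi:K\to K'$ be a commensuration from $M$ to $M'$. For each $g\in M$, the group $(gDg^{-1})^*$ is conjugate to a unique $D_\alpha$. A given $\alpha$ occurs for a proportion $\rho_\alpha/\rho$ of the cosets $Kg$.
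\end{lemma}

\begin{proof}
The group $D=Z(U)\cap Z(P)$ is closed, and we have $Z(U)=U\times D$ and $Z(U_\alpha)=U_\alpha\times D_\alpha$. By Lemma~\ref{lem:link}, $\phi$ induces a bijection from the conjugates of $D$ to the conjugates of all the $D_\alpha$. Uniqueness of $\alpha$ follows from (F3).

The normalizers of $D$ and $D_\alpha$ are $X$ and $X_\alpha$. The $K$-orbit of $gDg^{-1}$ corresponds to the double coset $KgX$. The stabilizer of $gDg^{-1}$ in $K$ has Euler characteristic equal to $\rho$ times the number of cosets of $K$ in $KgX$.

Let $p_\alpha$ be the proportion in question. Sum these Euler characteristics over the $K$-orbits belonging to $\alpha$, and compute the same sum in $M'$. This gives
\[\rho\,p_\alpha\,[M:K]=\rho_\alpha\,[M':K'].\]
Summing over $\alpha$ shows that the two indices are equal, and the lemma follows.
\end{proof}

\begin{lemma}\label{lem:gauge-suff}
Suppose a peripheral matching between $B$ and $B'$ has distribution $(\rho_\alpha/\rho)_\alpha$, and let $k=\rho\prod\rho_\alpha$. Then the disjoint union of $k$ copies of it extends to a matching between $M$ and $M'$.
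\end{lemma}

\begin{proof}
Call a non-empty finite set $\mathcal O$ of $P$-orbits of type $\alpha$ \emph{balanced} if
\[\rho\sum_{O\in\mathcal O}|O|=\rho_\alpha\sum_{O\in\mathcal O}|O'|.\]
By hypothesis, the set of all orbits of type $\alpha$ is balanced. We will use only that the $P$-orbits are partitioned into balanced sets.

Fix one such set $\mathcal O$, and put $\Xi_{\mathcal O}=\bigcup O$ and $\Xi'_{\mathcal O}=\bigcup O'$. Let $(P\times\langle b\rangle)\ast U$ act on $\Xi_{\mathcal O}\times[k/\rho_\alpha]$, with $P$ acting on the first factor, $b$ acting as a cycle on the second, and $U$ acting transitively on the product. Let $D$ act transitively on $[\rho_\alpha]$. The product of these actions is a transitive action of $X$ on $\Xi_{\mathcal O}\times[k]$, which extends the given action of $P$. Its point stabilizer is isomorphic to
\begin{equation}\label{eq:stab}
F_{\rho\rho_\alpha+1}\times\Big(\mathop{\ast}_{O\in\mathcal O}(P_O\times\Z)\ast\Z^n\ast F_{e-|\mathcal O|}\Big),\qquad e=k|\Xi_{\mathcal O}|/\rho_\alpha.
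\end{equation}
The group $D\times\langle b\rangle$ centralizes $P$ and permutes the $k$ copies of $O$ transitively. So for each copy, the inclusion of its stabilizer in $P$ is conjugate to the displayed inclusion of $P_O$ in \eqref{eq:stab}.

Exchanging the roles of $\rho$ and $\rho_\alpha$, we obtain a transitive action of $X_\alpha$ on $\Xi'_{\mathcal O}\times[k]$. Since $\mathcal O$ is balanced, $k|\Xi'_{\mathcal O}|/\rho=e$. The stabilizer is therefore again \eqref{eq:stab}, with each $P_O$ replaced by $(P_\alpha)_{O'}$. The peripheral matching supplies isomorphisms $P_O\to(P_\alpha)_{O'}$, and these extend to an isomorphism of the two stabilizers.

Doing this for every $\mathcal O$ defines actions of $M$ and $M'$ on $\Xi\times[k]$. Apply van Kampen's theorem to the corresponding covers of the graphs of spaces for $M$ and $M'$. It shows that $M\ltimes(\Xi\times[k])$ is obtained as follows.
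\begin{enumerate}
\item Start with $B\ltimes(\Xi\times[k])$.
\item For each $\mathcal O$, add an object with automorphism group \eqref{eq:stab}.
\item For each copy of each $O\in\mathcal O$, add an arrow which conjugates the two occurrences of $P_O$.
\item Take the full subgroupoid on $\Xi\times[k]$.
\end{enumerate}
The result is unchanged if an occurrence of $P_O$ is replaced by a conjugate. The groupoid for $M'$ has the same description, and we have matched all of the data. Hence $\theta$ extends.
\end{proof}

\subsection{The groups $G_w$ and $H_w$}\label{subsec:groups}

Divide $I=[6]$ into the two \emph{sides} $\{1,2,3\}$ and $\{4,5,6\}$. Let
\[T=\langle s_1,s_2,s_3\rangle\times\langle s_4,s_5,s_6\rangle\]
be the product of two copies of $\Z/2\ast\Z/2\ast\Z/2$.

Let $J=\{o_a,c_a:a\in I\}$ be a set of twelve \emph{labels}; the letters stand for orientation and color. Put $\Sigma_{o_a}=\{0,1\}$, and let the $\Sigma_{c_a}$ be finite sets with at least three elements. We call the $\Sigma_j$ \emph{alphabets}, and set $\Sigma=\prod_{j\in J}\Sigma_j$.

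Let $w=(\rho_\alpha/\rho)_{\alpha\in\Sigma}$ be a positive rational probability vector, written with least common denominator. We build two RAAGs in four steps.
\begin{enumerate}
\item For $j\in J$, let $L_j=P_j\ast F_{|\Sigma_j|-1}$ and $L_j'=\mathop{\ast}_{\sigma\in\Sigma_j}P_{j,\sigma}$, as in Lemma~\ref{lem:label}.
\item For $a\in I$, attach gauges with weights $(1,1)$ to $P_{o_a}<L_{o_a}$ and to $P_{o_a,0},P_{o_a,1}<L'_{o_a}$. Call the results $M_a$ and $M_a'$.
\item Let $B$ be generated by the groups $L_{c_a}$ and $M_a$ and by free abelian groups $Y_a$, for $a\in I$, subject to the following relations. The twelve groups $L_j$ commute pairwise. The group $M_a$ commutes with $L_{c_a}$, with $Y_a$, and with $M_{a'}$ whenever $a'$ is on the opposite side from $a$. Define $B'$ in the same way from $L'_j$, $M'_a$ and $Y_a$.
\item Let $P=\prod_jP_j<B$, and let $P_\alpha=\prod_jP_{j,\alpha_j}<B'$ for $\alpha\in\Sigma$. Attach gauges with weights $\rho_\alpha$, and call the results $G_w$ and $H_w$.
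\end{enumerate}
There are twenty-five ranks to choose: twelve for the $P_j$, six for the $Y_a$, and seven for the groups $U$ in the gauges. We fix them, once and for all, to be distinct positive multiples of $100$. The free abelian groups $P_j$, $P_{j,\sigma}$, $Y_a$, $U$ and $U_\alpha$ are called \emph{marked}.

\begin{lemma}\label{lem:marked}
The groups $G_w$ and $H_w$ have trivial center, and their dimensions are bounded independently of $\Sigma$ and $w$. Their atoms of rank at least $100$ are exactly the conjugates of the marked subgroups. The hypothesis of Lemma~\ref{lem:gauge-nec} holds for $G_w,H_w$ and for $M_a,M_a'$.
\end{lemma}

\begin{proof}
A RAAG with a gauge attached has trivial center. Indeed, a central vertex would lie in $U$ or $D$, whereas $D$ is non-abelian free and $U$ does not commute with $b$.

Next we check that the link of a marked subgroup has no central vertex.
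\begin{itemize}
\item The link of $P_j$ or $P_{j,\sigma}$ contains all the groups from step (1) with label other than $j$, and no vertex of that link commutes with all eleven.
\item The link of $Y_a$ generates $M_a$ or $M_a'$.
\item The link of a group $U$ or $U_\alpha$ from step (4) generates a non-abelian free group.
\item For a group $U$ or $U_\alpha$ from step (2), the link generates the product of a non-abelian free group and a proper free product, one of whose free factors is $Y_a$.
\end{itemize}
So marked subgroups are atoms. By Lemma~\ref{lem:atoms}(2), every other atom is conjugate to a group generated by unmarked vertices. A clique has at most $26$ unmarked vertices: one for each label and two for each of the seven attachments. It also meets at most one marked subgroup of each rank. This proves the statements about $G_w$ and $H_w$.

In $M_a$ and $M'_a$ themselves, $U$ and the $U_\alpha$ are atoms. Every other class of twins has size congruent to $1$ modulo $100$.
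\end{proof}

\subsection{A necessary condition}

\begin{prop}\label{prop:nec}
Suppose $G_w$ and $H_w$ are commensurable. Then there are a finite set $\Omega$ with the uniform measure, functions $\ell_j$ from $\Omega$ to the probability vectors on $\Sigma_j$, and partitions of $\Omega$ with averaging operators $e_a$, for $a\in I$, such that:
\begin{enumerate}
\item $w=\E_{\omega}\bigotimes_{j}\ell_j(\omega)$;
\item $e_a$ and $e_{a'}$ commute when $a$ and $a'$ are on opposite sides;
\item $e_a\ell_{c_a}=\ell_{c_a}$ and $e_a\ell_{o_a}=(\frac12,\frac12)$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose a commensuration $\phi:K\to K'$ with $K$ normal in $G_w$, and let $\Omega=G_w/K$. By Lemma~\ref{lem:marked}, for $g\in G_w$ the atom $(gP_jg^{-1})^*$ is conjugate to $P_{j,\tau_j(g)}$ for a unique $\tau_j(g)\in\Sigma_j$. The function $\tau_j$ descends to $\Omega$, and is invariant under right multiplication by the centralizer of $P_j$. Let $\ell_j(\omega)$ be the law of $\tau_j$ on the coset $\omega L_j$. Let $e_a$ average over the cosets $\omega M_a$.

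Statement (2) holds because $M_a$ and $M_{a'}$ commute. The first equation in (3) holds because $M_a$ commutes with $L_{c_a}$.

Consider the gauges from step (4). Suppose $(gDg^{-1})^*$ is conjugate to $D_\alpha$. It commutes with $(gP_jg^{-1})^*$, so $D_\alpha$ commutes with $P_{j,\tau_j(g)}$ by (F3). Hence $\alpha_j=\tau_j(g)$. By Lemma~\ref{lem:gauge-nec}, the law of $(\tau_j)_j$ is $w$.

Now multiply a uniformly random $\omega$ on the right by independent uniform elements $l_j$ of the images of the $L_j$. The result is still uniform, and $\tau_j(\omega\prod_il_i)=\tau_j(\omega l_j)$. This proves (1).

It remains to show that $\tau_{o_a}$ is uniformly distributed on each coset $gM_a$. Composing $\phi$ with conjugations, we may assume that $g=1$ and $Y_a^*=Y_a$. The group $M_a=Z(Y_a)\cap Z(L_{c_a})$ is closed, so $M_a^*=M_a'$ by Lemma~\ref{lem:link}. Thus $\phi$ restricts to a commensuration from $M_a$ to $M_a'$. Apply Lemma~\ref{lem:gauge-nec} to this restriction. As above, \eqref{eq:roots} and (F3) show that the index which that lemma assigns to $m\in M_a$ is $\tau_{o_a}(m)$. The weights are $(1,1)$, so we are done.
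\end{proof}

\subsection{A sufficient condition}

\begin{definition}[Models]
A \emph{$T$-space} is a standard probability space $\Omega$ with a measure-preserving right action of $T$ and a measurable parity function $\Omega\to\{0,1\}$ for each side. The generator $s_a$ must reverse the parity of its own side and preserve the other one.

A \emph{model} is a $T$-space together with measurable functions $\ell_j$, each taking finitely many values among the positive rational probability vectors on $\Sigma_j$, such that
\begin{equation}\label{eq:model}
\ell_{c_a}(\omega s_a)=\ell_{c_a}(\omega),\qquad
\ell_{o_a}(\omega s_a)=(1,1)-\ell_{o_a}(\omega),\qquad
\ell_{o_a}(\omega s_{a'})=\ell_{o_a}(\omega)
\end{equation}
for all $a$, and all $a'$ on the opposite side. The \emph{law} of the model is $\E_\omega\bigotimes_j\ell_j(\omega)$. A model is \emph{finite} if $\Omega$ is a finite set with the uniform measure.
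\end{definition}

\begin{prop}\label{prop:suff}
If $w$ is the law of a finite model, then $G_w$ and $H_w$ are strongly commensurable. If $w$ is rational and is the law of an arbitrary model, then $G_w$ and $H_w$ admit a measured matching.
\end{prop}

\begin{proof}
We first choose finitely many matchings. For each value $p$ of $\ell_{c_a}$, Lemma~\ref{lem:label} gives a peripheral matching between $L_{c_a}$ and $L'_{c_a}$ with distribution $p$.

For each value $p$ of $\ell_{o_a}$, take peripheral matchings between $L_{o_a}$ and $L'_{o_a}$ with distributions $p$ and $(1,1)-p$, on sets of the same size. Their union has distribution $(\frac12,\frac12)$. Lemma~\ref{lem:gauge-suff} then gives a matching between $M_a$ and $M'_a$ on a set $\{0,1\}\times[N]$. Its restriction to $L_{o_a}$ preserves each half, and has distribution $p$ on the first half and $(1,1)-p$ on the second. Passing to disjoint unions of copies, we may use the same $N$ for all of these matchings, including those for the $L_{c_a}$.

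Let $\Xi=\Omega\times[N]^J$. We define matchings on $\Xi$ as follows, with the same rules for the primed groups.
\begin{itemize}
\item Over $\omega$, the group $L_{c_a}$ acts on coordinate $c_a$, through the matching chosen for $\ell_{c_a}(\omega)$.
\item Identify the pair $\{\omega,\omega s_a\}$ with $\{0,1\}$ using the parity of the side of $a$. The group $M_a$ acts on this pair and on coordinate $o_a$, through the matching chosen for the value of $\ell_{o_a}$ at the point of parity $0$.
\item The group $Y_a$ acts trivially, and $\theta$ is the identity on it.
\end{itemize}

We check the hypotheses of Observation~\ref{obs:glue}. The groups $L_j$ fix $\omega$ and use distinct coordinates. The group $M_a$ can change $\omega$ only to $\omega s_a$. By \eqref{eq:model}, this affects neither the rule for $L_{c_a}$ nor the rule for $M_{a'}$, when $a'$ is on the opposite side. Since also $s_as_{a'}=s_{a'}s_a$, we obtain a matching between $B$ and $B'$, which is measured if $\Omega$ is not finite.

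A $P$-orbit has the form $O=\{\omega\}\times\prod_jO_j$. Assign to it the type $\alpha$ whose coordinates are the types of the $O_j$, and the $P_\alpha$-orbit $O'=\{\omega\}\times\prod_jO_j'$. The product of the conjugating arrows for the $O_j$ is a conjugating arrow for $O$. So the matching is peripheral, and its distribution is $w$. If the model is finite, Lemma~\ref{lem:gauge-suff} completes the proof.

In the general case, we may assume $\Omega$ has no atoms by multiplying it with $[0,1]$. Define the \emph{sort} of a $P$-orbit to be its position in $[N]^J$, together with the parities and the values of the $\ell_j$ at $\omega$. There are finitely many sorts $s$. Let $x_s$ be the measure of the set $\Omega_s$ of points over which the sort $s$ occurs. As the distribution is $w$, we have
\[\sum_{s\text{ of type }\alpha}x_s\big(\rho|O_s|-\rho_\alpha|O_s'|\big)=0\]
for each $\alpha$.

The non-negative solutions of this equation form a rational polyhedral cone. So $x_s=\sum_\nu\lambda_\nu n_{\nu,s}$ for finitely many reals $\lambda_\nu>0$ and non-negative integer solutions $n_\nu$. Cut each $\Omega_s$ into pieces, with $n_{\nu,s}$ pieces of measure $\lambda_\nu$ for each $\nu$. Identify all pieces having the same $\nu$ by measure-preserving bijections.

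Outside an invariant null set, this partitions the $P$-orbits into balanced sets of finitely many forms. Apply the proof of Lemma~\ref{lem:gauge-suff}, making the same choices for all sets of the same form. The resulting actions preserve the measure, and the resulting isomorphism is Borel.
\end{proof}

\begin{lemma}\label{lem:bilip}
All of the groups $G_w$ and $H_w$, for all choices of $\Sigma$ and $w$, are bilipschitz equivalent.
\end{lemma}

\begin{proof}
Finitely generated non-abelian free groups are bilipschitz equivalent \cite{Pap}. The groups $G_w$ are graph products over one graph, and they differ only in the ranks of some non-abelian free vertex groups. So they are bilipschitz equivalent, by Lemma~\ref{lem:products}. The same applies to the $H_w$ for a fixed $\Sigma$.

Finally, the uniform vector $u$ on $\Sigma$ is the law of a finite model in which every $\ell_j$ is uniform. So $G_u$ and $H_u$ are strongly commensurable. Pairing up coset representatives gives a bijective quasi-isometry between them.
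\end{proof}

\section{Nonlocal games and the main theorems}\label{sec:games}

\subsection{Games and representations}

A \emph{game} consists of a rational probability distribution $\mu$ on $[n]^2$ and a function $\beta:[n]^2\times[k]^2\to\{0,1\}$. A \emph{strategy} consists of a unit vector $\xi$ in a Hilbert space and, for $x,y\in[n]$, families of orthogonal projections $(E^x_i)_{i\in[k]}$ and $(E'^y_j)_{j\in[k]}$. Each family sums to $1$, and every $E^x_i$ commutes with every $E'^y_j$. The value of the strategy is
\begin{equation}\label{eq:value}
\sum_{x,y,i,j}\mu(x,y)\,\beta(x,y,i,j)\,\langle E^x_iE'^y_j\xi,\xi\rangle.
\end{equation}
Let $\val^{\mathrm{co}}$ be the supremum of all values. Let $\val^*$ be the supremum over those strategies in which the Hilbert space is a tensor product of two finite-dimensional spaces, with $E$ acting on the first and $E'$ on the second.

\begin{thm}[\cite{MIP}]\label{thm:mip}\leavevmode
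\begin{enumerate}
\item There is an algorithm which assigns to each Turing machine a game, with $\val^*=1$ if the machine halts and $\val^*\le\frac12$ otherwise.
\item There is a game with $\val^*\le\frac12$ and $\val^{\mathrm{co}}=1$.
\end{enumerate}
\end{thm}

\begin{thm}[\cite{LS}]\label{thm:fd}
Every unitary representation of a finitely generated free group is weakly contained in the family of its unitary representations with finite image.
\end{thm}

For $z\in\mathbb Q[T]$ and a unitary representation $\pi$ of $T$, let $\lambda_z(\pi)$ be the supremum of $\operatorname{Re}\langle\pi(z)\xi,\xi\rangle$ over unit vectors $\xi$.

\begin{lemma}\label{lem:z}
From a game one can compute $z\in\mathbb Q[T]$ with the following properties.
\begin{enumerate}
\item The supremum of $\lambda_z$ over finite-dimensional representations is $\val^*$.
\item The supremum of $\lambda_z$ over representations with finite image is at least $\val^*$.
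\item The supremum of $\lambda_z$ over all representations is at least $\val^{\mathrm{co}}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $N=n(k-1)\ge3$. Let $\Lambda$ be the free product of $N$ groups $\langle t_{x,i}\rangle$ of order two, where $x\in[n]$ and $i<k$. In $\mathbb Q[\Lambda]$, put $p_{x,i}=(1+t_{x,i})/2$ and $p_{x,k}=1$, and set
\[q_{x,i}=p_{x,i}(1-p_{x,i-1})\cdots(1-p_{x,1}),\qquad m_{x,i}=q_{x,i}^*q_{x,i}.\]
Define $z=\sum\mu(x,y)\beta(x,y,i,j)\,m_{x,i}\otimes m_{y,j}\in\mathbb Q[\Lambda\times\Lambda]$.

A strategy gives a representation of $\Lambda\times\Lambda$ in which the two families $p$ act as $E$ and $E'$. The two families $m$ then also act as $E$ and $E'$, so $\langle z\xi,\xi\rangle$ equals \eqref{eq:value}.

Conversely, in any representation the $m_{x,i}$ are positive, and their sum over $i$ telescopes to $1$. A finite-dimensional unitary representation of $\Lambda\times\Lambda$ is a direct sum of tensor products. On each tensor factor, Naimark dilation replaces the $m_{x,i}$ by projections on a larger finite-dimensional space. This proves (1) and (3) for $\Lambda\times\Lambda$.

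The group $\Lambda$ embeds, computably and with finite index, in $\Z/2\ast\Z/2\ast\Z/2$. To see this, retract onto the infinite dihedral group generated by the first two factors, and take the preimage of a dihedral subgroup of index $N-2$. So we may regard $z$ as an element of $\mathbb Q[T]$. Restriction and induction of representations give (1) and (3) for $T$.

For (2), choose a finite-index subgroup $F\times F<T$ with $F$ free, and let $\pi$ be finite-dimensional. Its restriction to $F\times F$ is a sum of tensor products. By Theorem~\ref{thm:fd}, this restriction is weakly contained in the representations with finite image. The same is then true of the representation induced from it, which contains $\pi$. Thus (2) follows from (1).
\end{proof}

\subsection{A linear test}

For a function $\Phi$ on $\Sigma$, we write $w(\Phi)=\sum_\alpha w_\alpha\Phi(\alpha)$.

\begin{prop}\label{prop:test}
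From a game one can compute alphabets $\Sigma_j$ and a function $\Phi:\Sigma\to\mathbb Q$ such that the following hold.
\begin{enumerate}
\item If $\val^*\le\frac12$ and $G_w$ is commensurable to $H_w$, then $w(\Phi)\le\frac18$.
\item If $\val^{\mathrm{co}}=1$, then the law $w$ of some model satisfies $w(\Phi)>\frac38$.
\item If $\val^*=1$, then the model in (2) can be taken to be finite.
\end{enumerate}
\end{prop}

\begin{proof}
Let $z=\sum z_gg$ be as in Lemma~\ref{lem:z}, and put $\|z\|=\sum|z_g|$. Let $T_r$ denote the ball of radius $r$ in $T$, and choose $r$ so that $T_r$ contains the support of $z$.

Choose a rational $\varepsilon>0$ with $3\varepsilon(\|z\|+1)<\frac1{10}$. By truncating and rounding, compute a finite set $\Delta\subset\mathbb Q$ with $|\Delta|\ge3$ and a map $q:\mathbb R\to\Delta$ such that $\|q(\gamma)-\gamma\|_2\le\varepsilon$ for a standard Gaussian variable $\gamma$. Put
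\[R=\max_{x\in\Delta}|x|,\qquad\kappa=2R^2(r+1)\|z\|.\]

Let each $\Sigma_{c_a}$ be the set of functions $T_{r+1}\to\Delta$. For $\alpha\in\Sigma$, $a\in I$ and $g\in T_r$, define
\[v_{a,g}(\alpha)=\begin{cases}\alpha_{c_a}(g)&\text{if }\alpha_{o_a}=0,\\ \alpha_{c_a}(s_ag)&\text{if }\alpha_{o_a}=1.\end{cases}\]
Let $\mathrm{err}(\alpha)$ be $0$ if $v_{a,g}(\alpha)$ is independent of $a$ for every $g$, and $1$ otherwise. Set
\[\Phi=\sum_gz_g\,v_{1,g}\,v_{2,1}-\tfrac12v_{2,1}^2-2\kappa^2\,\mathrm{err}.\]

\emph{Proof of (1).} Take $\Omega$, $\ell_j$ and $e_a$ from Proposition~\ref{prop:nec}. The $e_a$ are orthogonal projections, so $\pi(s_a)=2e_a-1$ defines a finite-dimensional unitary representation of $T$ on $L^2(\Omega)$.

Choose $\omega$ uniformly, and then choose the $\alpha_j$ independently according to the $\ell_j(\omega)$. Then $\alpha$ has law $w$. Let $f_{a,g}(\omega)$ and $x_{a,g}(\omega)$ be the conditional means of $v_{a,g}(\alpha)$ and $\alpha_{c_a}(g)$. Writing $\ell_{o_a}=(p,1-p)$, we have
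\[f_{a,g}=p\,x_{a,g}+(1-p)\,x_{a,s_ag}.\]
The functions $x_{a,g}$ are constant on the cells of the $a$th partition, and $e_ap=\frac12$. Therefore
\begin{equation}\label{eq:reflect}
\pi(s_a)f_{a,g}=f_{a,s_ag}\qquad\text{whenever }g,s_ag\in T_r.
\end{equation}

Let $\delta=w(\mathrm{err})$ and $\xi=f_{2,1}$. By Jensen's inequality,
\[\|f_{a,g}-f_{a',g}\|\le2R\sqrt\delta\qquad\text{and}\qquad\|\xi\|^2\le w(v_{2,1}^2)\le R^2.\]
Using \eqref{eq:reflect} and induction on the word length $|g|$, we obtain
\[\|\pi(g)\xi-f_{a,g}\|\le2R(|g|+1)\sqrt\delta\]
for all $a\in I$ and $g\in T_r$.

The variables $v_{1,g}$ and $v_{2,1}$ depend on disjoint sets of labels, so $w(v_{1,g}v_{2,1})=\langle f_{1,g},\xi\rangle$. Since $\lambda_z(\pi)\le\frac12$, we conclude that
\[w(\Phi)\le\langle\pi(z)\xi,\xi\rangle-\tfrac12\|\xi\|^2+\kappa\sqrt\delta-2\kappa^2\delta\le\kappa\sqrt\delta-2\kappa^2\delta\le\tfrac18.\]

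\emph{Proof of (2) and (3).} By Lemma~\ref{lem:z}, there are a representation $\pi$ and a unit vector $\xi$ with $\operatorname{Re}\langle\pi(z)\xi,\xi\rangle>0.99$. In case (3) we take $\pi$ to have finite image.

Give $\mathbb R^T$ the law of the centered Gaussian process with covariance
\[\E[\omega(g)\omega(h)]=\operatorname{Re}\langle\pi(g)\xi,\pi(h)\xi\rangle.\]
This law is invariant under the right action $(\omega g)(h)=\omega(gh)$. Multiplying by $\{0,1\}^2$ to record parities gives a $T$-space $\Omega$. Put $f(\omega)=q(\omega(1))$.

Define $\alpha(\omega)\in\Sigma$ as follows. Let $\alpha_{o_a}(\omega)$ be the parity of $\omega$ for the side of $a$. Let $\alpha_{c_a}(\omega)$ be the function $g\mapsto f(\omega'g)$, where $\omega'$ is the point of $\{\omega,\omega s_a\}$ at which that parity is $0$. The point masses at the $\alpha_j(\omega)$ satisfy \eqref{eq:model}. Moreover,
\[v_{a,g}(\alpha(\omega))=f(\omega g)=q(\omega(g))\]
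for every $a$, so $\mathrm{err}(\alpha(\omega))=0$. Applying $q$ changes each second moment of the process by at most $3\varepsilon$. Hence
\[\E\,\Phi(\alpha(\omega))>0.99-\tfrac12-3\varepsilon(\|z\|+1)>\tfrac38.\]

If $\pi$ has finite image, then almost every $T$-orbit in $\Omega$ is finite. In this case we replace $\Omega$ by one finite orbit on which the average of $\Phi(\alpha(\omega))$ exceeds $\frac38$.

Finally, let $\ell_j(\omega)$ be the convex combination of the point mass at $\alpha_j(\omega)$ with the uniform vector, in which the latter has a small fixed rational weight. This is the required model.
\end{proof}

\subsection{Sampling the set of laws}

Proposition~\ref{prop:test} does not tell us which $w$ to examine. We now show that a computable finite list suffices.

Let $u_j$ be the uniform vector on $\Sigma_j$, and let $N_j\subset\mathbb R^{\Sigma_j}$ be the space of vectors with coordinate sum zero. For $S\subset J$, put
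\[N_S=\bigotimes_{j\in S}N_j\otimes\bigotimes_{j\notin S}\mathbb Ru_j\subset\mathbb R^\Sigma.\]

\begin{lemma}\label{lem:span}
There is a family $\mathcal J$ of subsets of $J$, independent of the alphabets, such that the laws of finite models span $\bigoplus_{S\in\mathcal J}N_S$. The same holds for the laws of all models, possibly with a different family.
\end{lemma}

\begin{proof}
Call a function $f_j$ on a $T$-space \emph{allowed} for the label $j$ if it is measurable, takes finitely many rational values, and satisfies the following condition. For $j=c_a$, it is invariant under $s_a$. For $j=o_a$, it changes sign under $s_a$ and is invariant under the generators of the opposite side.

Let $\mathcal J$ consist of the sets $S$ for which some finite $T$-space carries allowed functions with $\E\prod_{j\in S}f_j\neq0$. This definition does not involve the alphabets.

In a model, $\ell_j-u_j$ is a sum of allowed functions times vectors of $N_j$. Expanding the tensor product shows that the law of a finite model lies in $\bigoplus_{S\in\mathcal J}N_S$.

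Conversely, let the functions $f_j$ witness that $S\in\mathcal J$, and choose rational vectors $\zeta_j\in N_j$. For small rationals $x_j$, setting $\ell_j=u_j+x_jf_j\zeta_j$ for $j\in S$ and $\ell_j=u_j$ otherwise defines a finite model. Its law is a polynomial in the $x_j$, so the coefficients of this polynomial lie in the span of the laws. The coefficient of $\prod_{j\in S}x_j$ is a nonzero multiple of $\bigotimes_{j\in S}\zeta_j\otimes\bigotimes_{j\notin S}u_j$. Thus the span contains $N_S$.

For the last statement, omit the word ``finite'' throughout.
\end{proof}

\begin{lemma}\label{lem:net}
There is an algorithm which, given the alphabets and a function $\Phi:\Sigma\to\mathbb Q$, outputs a finite set $\mathcal F$ of positive rational probability vectors with the following property. If the law $t$ of some finite model satisfies $t(\Phi)>\frac38$, then some $w\in\mathcal F$ is the law of a finite model and satisfies $w(\Phi)>\frac14$.
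\end{lemma}

\begin{proof}
The family $\mathcal J$ is one fixed finite object, so it may be built into the algorithm. We can therefore compute the dimension $m$ of the span in Lemma~\ref{lem:span}. Enumerate finite models until $m$ linearly independent laws $t_1,\dots,t_m$ have appeared.

Choose a rational $0<\eta<1$ with $2\eta\max|\Phi|<\frac18$, and an integer $N\ge m/\eta$. Let $\mathcal F$ be the set of positive probability vectors in the lattice $\frac1N\bigoplus_i\Z t_i$. This set is finite and computable.

Given $t$, write $t=\sum x_it_i$. The $x_i$ are rational and sum to $1$. Round each $(1-\eta)x_i$ up to a multiple of $1/N$. The rounded numbers have sum at most $1$, and we add the remainder to the first of them. This gives $y_i\in\frac1N\Z$ with $y_i\ge(1-\eta)x_i$ and $\sum y_i=1$. Then
\[w=\sum y_it_i=(1-\eta)t+\sum\big(y_i-(1-\eta)x_i\big)t_i\]
is a rational convex combination of laws of finite models. It is therefore the law of a disjoint union of copies of those models. Moreover, $w\in\mathcal F$ and $w(\Phi)\ge t(\Phi)-2\eta\max|\Phi|>\frac14$.
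\end{proof}

\subsection{Proofs of the main theorems}

Write $W_w=W(G_w,H_w)$. The defining graph of this RACG is computable from the alphabets and $w$.

\begin{proof}[Proof of Theorem~\ref{thmA}]
By Lemma~\ref{lem:marked}, the defining graphs of the groups $W_w$ have bounded clique number. Fix any one of the groups $G_w$, call it $G_0$, and let $A_0=A(G_0)$. By Lemmas~\ref{lem:bilip} and~\ref{lem:products}, every $\Pi(G_w,H_w)$ is bilipschitz equivalent to $\Pi(G_0,G_0)$. So every $W_w$ is quasi-isometric to $A_0$, by Proposition~\ref{prop:yes}.

Suppose we could decide whether $W_w$ is commensurable to a RAAG. Given a Turing machine, compute the game of Theorem~\ref{thm:mip}(1), the function $\Phi$ of Proposition~\ref{prop:test}, and the set $\mathcal F$ of Lemma~\ref{lem:net}. For each $w\in\mathcal F$ with $w(\Phi)>\frac14$, ask whether $W_w$ is commensurable to a RAAG.

If the machine halts, then one of these vectors $w$ is the law of a finite model. By Propositions~\ref{prop:suff} and~\ref{prop:yes}, the answer for this $w$ is yes.

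If the machine does not halt, then by Proposition~\ref{prop:test}(1), the groups $G_w$ and $H_w$ are not commensurable for any of these vectors. By Theorem~\ref{thm:no}, every answer is no.

We could therefore solve the halting problem, which is impossible.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corB}]
One can enumerate all RAAGs, presentations of the finite-index subgroups of a finitely presented group, and isomorphisms between finitely presented groups. So the set of graphs $\Gamma$ with $W_\Gamma$ commensurable to a RAAG is recursively enumerable. By Theorem~\ref{thmA}, its complement is not.

Each instance of commensurability has a finite certificate and so is provable in ZFC. If ZFC is consistent, the graphs which it proves to lie in the complement therefore form a recursively enumerable subset of the complement. This subset must be proper.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmC}]
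Apply Proposition~\ref{prop:test} to the game of Theorem~\ref{thm:mip}(2). The laws of all models form a convex set, and by Lemma~\ref{lem:span} its affine hull is defined over $\mathbb Q$. So the rational points of this set are dense in it. By Proposition~\ref{prop:test}(2), some model has a rational law $w$ with $w(\Phi)>\frac38$. Let $W=W_w$ and $A=A(G_w)$.

The groups $G_w$ and $H_w$ are bilipschitz equivalent by Lemma~\ref{lem:bilip}, and they admit a measured matching by Proposition~\ref{prop:suff}. By Lemma~\ref{lem:products}, the same is true of $\Pi(G_w,H_w)$ and $\Pi(G_w,G_w)$. Proposition~\ref{prop:yes} now shows that $W$ and $A$ are quasi-isometric and measure equivalent.

On the other hand, $G_w$ and $H_w$ are not commensurable, by Proposition~\ref{prop:test}(1). By Theorem~\ref{thm:no}, $W$ is commensurable to no RAAG.
\end{proof}

\begin{thebibliography}{JNVWY20}

\bibitem[Bar07]{Bar}
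D.~A. Barkauskas, \emph{Centralizers in graph products of groups}, J. Algebra \textbf{312} (2007), 9--32.

\bibitem[BKS08]{BKS}
M. Bestvina, B. Kleiner, and M. Sageev, \emph{The asymptotic geometry of right-angled Artin groups.~I}, Geom. Topol. \textbf{12} (2008), 1653--1699.

\bibitem[BK16]{BK}
P. Burton and A.~S. Kechris, \emph{Weak containment of measure preserving group actions}, arXiv:1611.07921.

\bibitem[CKZ19]{CKZ}
M. Casals-Ruiz, I. Kazachkov, and A. Zakharov, \emph{On commensurability of right-angled Artin groups I: RAAGs defined by trees of diameter 4}, Rev. Mat. Iberoam. \textbf{35} (2019), 521--560.

\bibitem[Cas25]{Cas}
C.~H. Cashen, \emph{RAAGedy right-angled Coxeter groups II: in the quasiisometry class of the tree RAAGs}, arXiv:2504.06911.

\bibitem[CDEK25]{CDEK}
C.~H. Cashen, P. Dani, A. Edletzberger, and A. Karrer, \emph{RAAGedy right-angled Coxeter groups}, arXiv:2506.16789.

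\bibitem[CE24]{CE}
C.~H. Cashen and A. Edletzberger, \emph{Visual right-angled Artin subgroups of two-dimensional right-angled Coxeter groups}, arXiv:2405.04817.

\bibitem[DL20]{DL}
P. Dani and I. Levcovitz, \emph{Right-angled Artin subgroups of right-angled Coxeter and Artin groups}, arXiv:2003.05531.

\bibitem[DJ00]{DJ}
M.~W. Davis and T. Januszkiewicz, \emph{Right-angled Artin groups are commensurable with right-angled Coxeter groups}, J. Pure Appl. Algebra \textbf{153} (2000), 229--235.

\bibitem[EH24]{EH}
A. Escalier and C. Horbez, \emph{Graph products and measure equivalence: classification, rigidity, and quantitative aspects}, arXiv:2401.04635.

\bibitem[Fri12]{Fri}
T. Fritz, \emph{Tsirelson's problem and Kirchberg's conjecture}, Rev. Math. Phys. \textbf{24} (2012), 1250012.

\bibitem[Gen25]{Gen}
A. Genevois, \emph{Flat braid groups, right-angled Artin groups, and commensurability}, arXiv:2502.17917.

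\bibitem[HH22]{HH}
C. Horbez and J. Huang, \emph{Measure equivalence classification of transvection-free right-angled Artin groups}, J. \'Ec. polytech. Math. \textbf{9} (2022), 1021--1067.

\bibitem[Hua17]{Hua}
J. Huang, \emph{Quasi-isometric classification of right-angled Artin groups I: the finite out case}, Geom. Topol. \textbf{21} (2017), 3467--3537.

\bibitem[J\'S01]{JS}
T. Januszkiewicz and J. \'Swi\k{a}tkowski, \emph{Commensurability of graph products}, Algebr. Geom. Topol. \textbf{1} (2001), 587--603.

\bibitem[JNVWY20]{MIP}
Z. Ji, A. Natarajan, T. Vidick, J. Wright, and H. Yuen, \emph{$\mathrm{MIP}^*=\mathrm{RE}$}, arXiv:2001.04383; see also Commun. ACM \textbf{64} (2021), no.~11, 131--138.

\bibitem[KK13]{KK}
S. Kim and T. Koberda, \emph{Embedability between right-angled Artin groups}, Geom. Topol. \textbf{17} (2013), 493--530.

\bibitem[LS04]{LS}
A. Lubotzky and Y. Shalom, \emph{Finite representations in the unitary dual and Ramanujan groups}, Discrete geometric analysis, Contemp. Math., vol.~347, Amer. Math. Soc., 2004, pp.~173--189.

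\bibitem[Pap95]{Pap}
P. Papasoglu, \emph{Homogeneous trees are bilipschitz equivalent}, Geom. Dedicata \textbf{54} (1995), 301--306.

\bibitem[Ser89]{Ser}
H. Servatius, \emph{Automorphisms of graph groups}, J. Algebra \textbf{126} (1989), 34--60.

\end{thebibliography}

\end{document}
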